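\documentclass[12pt]{article}

\usepackage{amssymb,amsthm,amsmath}
\usepackage{algorithm}
\usepackage{algpseudocode}
\usepackage{fullpage}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\disc}{\mathsf{disc}}
\newcommand{\herdisc}{\mathsf{herdisc}}
\newcommand{\detlb}{\mathsf{detLB}}
\newcommand{\piv}{\mathrm{piv}}

\title{Bounded Subdeterminants Imply Bounded\\ Hereditary Discrepancy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{titlepage}
\maketitle

\begin{abstract}
A theorem of Ghouila-Houri [C. R. Acad. Sci. Paris, 1962] states that totally unimodular matrices have hereditary discrepancy at most $1$. We prove that an integer matrix whose subdeterminants are at most $\Delta$ in absolute value has hereditary discrepancy $O(\Delta^2)$, regardless of its size. The earlier upper bounds in terms of subdeterminants, due to Matou\v{s}ek [Proc. of the AMS, 2013] and to Jiang and Reis [SOSA, 2022], grow with the number of rows and columns. For fixed $\Delta$, our coloring is found in expected polynomial time. It follows that any fractional vector can be rounded up or down in each coordinate, with no increase in cost, so that every row changes by $O(\Delta^2)$. We also obtain an approximate K\H{o}nig theorem: in a set system with bounded subdeterminants, the size of a smallest hitting set is within a constant factor of the largest number of disjoint sets.
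\end{abstract}
\thispagestyle{empty}
\end{titlepage}

\section{Introduction}

A {\em coloring} of a matrix $A \in \R^{m \times n}$ is a vector $x \in \{-1,1\}^n$, and $\disc(A)$ is the least value of $\|Ax\|_\infty$ over all colorings. The {\em hereditary discrepancy} $\herdisc(A)$ is the largest value of $\disc(A_S)$, where $A_S$ consists of the columns in $S \subseteq [n]$. We study how it depends on
\[
\Delta(A) := \max \{\, |\det B| \,:\, B \text{ is a square submatrix of } A \,\}.
\]
An integer matrix with $\Delta(A) \le 1$ is {\em totally unimodular}. Ghouila-Houri~\cite{gh62} showed that an integer matrix is totally unimodular exactly when $\herdisc(A) \le 1$.

Lov\'asz, Spencer, and Vesztergombi~\cite{lsv86} extended one direction of this theorem to all matrices. They proved $\herdisc(A) \ge \frac12 \detlb(A)$, where $\detlb(A)$ is the largest value of $|\det B|^{1/k}$ over all $k$ and all $k \times k$ submatrices $B$. They also asked for the other direction: is $\herdisc(A)$ bounded by a function of $\detlb(A)$? An example of Hoffman (see~\cite{m13}) shows that it is not, and there are set systems with $\detlb = O(1)$ and $\herdisc = \Omega(\log n)$~\cite{p10,nnn12}. Later work therefore allowed a dependence on the size of $A$. Improving on Matou\v{s}ek~\cite{m13}, Jiang and Reis~\cite{jr22} proved $\herdisc(A) \le O(\sqrt{\log m \log n}) \cdot \detlb(A)$, and Li and Nikolov~\cite{ln23} showed that this factor is tight for nearly all $m$.

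These results do not decide whether small subdeterminants alone force small discrepancy. The upper bounds tend to infinity with $n$ even when $\Delta(A) = 3$, while the examples only control $k$-th roots of determinants. We show that the dependence on the size of the matrix can be removed.

\begin{theorem}\label{thm:main}
Every matrix $A \in \Z^{m \times n}$ with $\Delta(A) \le \Delta$ has a coloring $x$ with $\|Ax\|_\infty \le O(\Delta^2)$. For each fixed $\Delta$, a randomized algorithm finds one in expected polynomial time.
\end{theorem}

Deleting columns cannot increase $\Delta(A)$, so the bound is hereditary.

\begin{corollary}\label{cor:her}
For every integer matrix $A$, $\herdisc(A) \le O(\Delta(A)^2)$.
\end{corollary}

The case $\Delta = 2$ follows from a theorem of Veselov and Chirkov~\cite{vc09}, which our proof uses. We know of no earlier bound independent of $m$ and $n$ for any $\Delta \ge 3$. A polynomial dependence on $\Delta$ is necessary, as the $1 \times 1$ matrix $(\Delta)$ shows. Among set systems, the family of all subsets of $[n]$ has $\herdisc \ge n/2$ and $\Delta \le n^{n/2}$, which gives a lower bound of $\Omega(\log \Delta / \log\log \Delta)$. We do not determine the optimal growth rate in either case (see Conjecture~\ref{conj}).

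\paragraph{Rounding linear programs.}
Integer programs with bounded subdeterminants are conjectured to be solvable in polynomial time. This is known, for example, when $\Delta \le 2$~\cite{awz17} and when every row has at most two nonzero entries~\cite{fjwy21}. Theorem~\ref{thm:main} gives an approximate version for every fixed $\Delta$. It preserves the cost and all integer bounds on the variables, and violates the other constraints by a constant.

\begin{corollary}\label{cor:round}
Let $A \in \Z^{m \times n}$ satisfy $\Delta(A) \le \Delta$, and let $y, c \in \R^n$. There is a vector $z$ with
\[
z_j \in \{\lfloor y_j \rfloor, \lceil y_j \rceil\} \ \text{ for all } j, \qquad c^\top z \le c^\top y, \qquad \|A(z-y)\|_\infty \le O(\Delta^2).
\]
For fixed $\Delta$ and rational data, it can be found in expected polynomial time.
\end{corollary}

The difficulty lies in the first condition. Gomory's group argument~\cite{g65} easily gives some $z \in \Z^n$ with $\|A(z-y)\|_\infty \le O(\Delta)$, but that vector may leave the unit cube containing $y$.

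\paragraph{Covering and packing.}
For a system $\mathcal F$ of nonempty sets, let $\tau(\mathcal F)$ be the size of a smallest hitting set and $\nu(\mathcal F)$ the largest number of pairwise disjoint members. If the incidence matrix is totally unimodular, then $\tau = \nu$ by the theorem of Hoffman and Kruskal~\cite{hk56}. This generalization of K\H{o}nig's theorem survives, up to a constant factor, for every fixed $\Delta$.

\begin{theorem}\label{thm:konig}
Let $A \in \{0,1\}^{m \times n}$ be the incidence matrix of a system $\mathcal F$ of nonempty sets, let $\Delta = \Delta(A)$, and let $c \ge 0$.
\begin{enumerate}
\item[(a)] The program $\min\{c^\top z : Az \ge \one,\ z \in \{0,1\}^n\}$ has integrality gap $O(\Delta^2)$.
\item[(b)] The program $\max\{c^\top z : Az \le \one,\ z \in \{0,1\}^n\}$ has integrality gap at most $(3\log_2 \Delta + 2)^{O(\Delta^2)}$.
\item[(c)] We have $\tau(\mathcal F) \le (3\log_2 \Delta + 2)^{O(\Delta^2)} \cdot \nu(\mathcal F)$.
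\end{enumerate}
\end{theorem}

\paragraph{Overview of proof of Theorem~\ref{thm:main}.}
Partial coloring needs about $\log n$ rounds to color $n$ columns, and this is the source of the dependence on $n$ in~\cite{jr22}. We skip almost all of these rounds. Let $B$ be a smallest submatrix with $|\det B| > \frac23 \Delta$, say of order $k$. We reduce the coloring problem in a single step to one on $O(\Delta^2 k)$ columns, however large $n$ is. Then $O(\log \Delta)$ rounds of partial coloring leave fewer than $k$ columns. By the choice of $B$, their subdeterminants are at most $\frac23 \Delta$, and we recurse.

For the reduction we pivot on $B$, after which all subdeterminants are below $3/2$. The main new ingredient is Lemma~\ref{lem:split}. It splits the columns of the pivoted matrix into $O(\Delta^2)$ blocks, each of which behaves either like a matrix with $\Delta = 2$ or like a totally unimodular matrix with one extra row. In Section~\ref{sec:blocks} we color each block, apart from $O(\Delta k)$ of its columns, with no error at all on the $k$ rows of $B$. Because of this exactness, undoing the pivot does not enlarge the error on the other rows.

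\paragraph{Notations and preliminaries.}
We write $A_{R,S}$ for the submatrix with rows in $R$ and columns in $S$, and $\one$ for the all-ones vector. A {\em minor} is the determinant of a square submatrix, and bounds on minors refer to absolute values. Floors and ceilings act coordinatewise. Vectors indexed by a subset of the columns are extended by zeros. A coordinate of $y \in [-1,1]^n$ is {\em fractional} if it is not $\pm 1$. Throughout, $\Delta \ge 1$.

If $Y$ is an $(s-1) \times s$ matrix of rank $s-1$, its {\em cofactor vector} is the vector $g \in \R^s$ such that $u^\top g = \det \binom{u^\top}{Y}$ for all $u \in \R^s$. It spans the kernel of $Y$.

We use three known results. The first is the equality case of the matroid union theorem of Edmonds and Nash-Williams, for three copies of a linear matroid.

\begin{theorem}[see Chapter 42 of~\cite{s03}]\label{thm:union}
Let $E$ be a matrix of rank $r$ with column set $H$. One can find in polynomial time a set $X \subseteq H$ with $|H \setminus X| \le 3r$, together with three disjoint subsets of $X$, each of which is a basis of the column space of $E_X$.
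\end{theorem}

\begin{theorem}[Rothvoss~\cite{r17}]\label{thm:rothvoss}
There are constants $\varepsilon, \delta, n_0 > 0$ with the following property. Let $n \ge n_0$, let $K \subseteq \R^n$ be a symmetric polyhedron of standard Gaussian measure at least $e^{-\delta n}$, and let $y \in (-1,1)^n$. With probability at least $1/2$, a polynomial-time algorithm finds a point of $(y+K) \cap [-1,1]^n$ with at least $\varepsilon n$ coordinates equal to $\pm 1$.
\end{theorem}

\begin{lemma}[\cite{lsv86}]\label{lem:lsv}
Let the entries of $A$ be at most $D \ge 1$ in absolute value. Suppose that for any $S \subseteq [n]$ we can request a coloring $x$ of $A_S$ with $\|A_S x\|_\infty \le h$. Given $y \in [0,1]^n$ and $c \in \R^n$, we can use $O(\log (2nD))$ requests to find $z \in \{0,1\}^n$ with $\|A(z-y)\|_\infty \le h+1$ and $c^\top z \le c^\top y$. Integral coordinates of $y$ are not changed.
\end{lemma}

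\begin{proof}
Let $t = \lceil \log_2 (nD) \rceil$. Round each $y_j$ to a multiple of $2^{-t}$ in a direction that does not increase the cost. This changes $Ay$ by at most $1$. For $s = t, \dots, 1$, request a coloring $x$ of the coordinates that are odd multiples of $2^{-s}$, and add $2^{-s}x$ or $-2^{-s}x$, whichever does not increase the cost. These steps stay in $[0,1]^n$, end at an integer point, and change $Ay$ by at most $h$ in total.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

\subsection{The Algorithm}

The recursion needs a slightly stronger statement, with no assumption on the minors. Given a real parameter $D > 0$, call a square submatrix of $A$ a {\em witness} if its determinant exceeds $D$ in absolute value.

\begin{lemma}\label{lem:color}
For $A \in \Z^{m \times n}$ and $D > 0$, Algorithm~\ref{alg} returns either a witness or a coloring $x$ with $\|Ax\|_\infty \le O(D^2)$. For fixed $D$, its expected running time is polynomial.
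\end{lemma}

Theorem~\ref{thm:main} is the case $D = \Delta$, in which there is no witness. The algorithm has two subroutines. Each runs in expected polynomial time, and each may stop early and return a witness instead of its stated output.

\begin{lemma}[Reduction]\label{lem:reduce}
Let $D \ge 1$, and let $B$ be a $k \times k$ submatrix of $A$ with $\frac23 D < |\det B| \le D$. One can find a set $F \subseteq [n]$ with $|F| \le 60 D^2 k$ and a point $y \in [-1,1]^F$ with the following property. From any $w \in \{-1,1\}^F$ one can compute a coloring $x \in \{-1,1\}^n$ with
\[
\|Ax\|_\infty \le \|A_F (w-y)\|_\infty + 15 D^2 .
\]
\end{lemma}

\begin{lemma}[Partial rounding]\label{lem:partial}
Let $D \ge 1$, $\rho \ge 2$ and $y \in [-1,1]^n$. One can find $y' \in [-1,1]^n$ with at most $n/\rho$ fractional coordinates and $\|A(y'-y)\|_\infty \le O(D \log (\rho D))$.
\end{lemma}

\begin{algorithm}[ht]
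\caption{$\textsc{Color}(A,D)$}\label{alg}
\begin{algorithmic}[1]
\State If an entry of $A$ is a witness, \textbf{return} it. Otherwise, if $A = 0$, \textbf{return} $\one$.
\State Call $\textsc{Color}(A, \frac23 D)$. If it gives a coloring, \textbf{return} it. Otherwise let $B$ be its output.
\State If $|\det B| > D$, \textbf{return} $B$. Otherwise let $k$ be the order of $B$. \label{line:top}
\State Compute $F$ and $y$ by Lemma~\ref{lem:reduce}.
\State Apply Lemma~\ref{lem:partial} to $A_F$ and $y$ with $\rho = 120 D^2$, obtaining $y'$.
\State Round the fractional coordinates of $y'$ by Lemma~\ref{lem:lsv}, obtaining $w \in \{-1,1\}^F$. Answer each request $S$ by calling $\textsc{Color}(A_S, \frac23 D)$. If such a call gives a submatrix, replace $B$ by it and go to line~\ref{line:top}. \label{line:lsv}
\State \textbf{Return} the coloring that Lemma~\ref{lem:reduce} computes from $w$.
\end{algorithmic}
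\end{algorithm}

\begin{proof}[Proof of Lemma~\ref{lem:color}]
Any witness found by one of the two subroutines is returned at once. If $D < 1$, the algorithm stops in its first line, so the recursion has depth $O(\log (2+D))$. Let $D \ge 1$.

The point $y'$ has at most $|F|/\rho \le k/2$ fractional coordinates. Hence a submatrix found in line~\ref{line:lsv} has order at most $k/2$, and its determinant exceeds $\frac23 D$ in absolute value. So line~\ref{line:top} is visited at most $1 + \log_2 n$ times, and each invocation makes $O(\log^2 (2nD))$ recursive calls. This gives the running time.

For the discrepancy, choose an absolute constant $\kappa$ such that $15D^2 + 2$, plus the error of Lemma~\ref{lem:partial} with $\rho = 120D^2$, is at most $\kappa D^2$ for all $D \ge 1$. We show by induction on the depth that every returned coloring satisfies $\|Ax\|_\infty \le 9\kappa D^2$. The recursive calls give colorings of discrepancy at most $h := 9 \kappa (\frac23 D)^2 = 4 \kappa D^2$, which settles the second line. In line~\ref{line:lsv} we apply Lemma~\ref{lem:lsv} to $(y'+\one)/2$ with $c = 0$, so $\|A_F(w-y')\|_\infty \le 2h+2$. The final coloring therefore has discrepancy at most $\kappa D^2 + 2h = 9\kappa D^2$.
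\end{proof}

\subsection{Splitting the Columns into Blocks}\label{sec:split}

This subsection and the next one prove Lemma~\ref{lem:reduce}. We argue as if $\Delta(A) \le D$. Whenever the construction relies on a bound for a minor, it is for a specific minor that the procedure has computed. If that bound fails, the identities \eqref{eq:minor} and \eqref{eq:border} below turn the minor into a witness.

Write $B = A_{R,G}$ and $d := |\det B|$. Let $M$ be the $m \times m$ matrix made of the columns of $A_G$ and the unit vectors $e_i$ with $i \notin R$. Then $|\det M| = d$. Define
\[
T := M^{-1} A .
\]
The rows of $T$ correspond to the columns of $M$. We call the $k$ rows that correspond to $A_G$ the {\em pivot rows}.

Every minor of $T$ is, up to sign, an $m \times m$ minor of $[\,T \mid I\,] = M^{-1}[\,A \mid M\,]$. All columns of $[\,A \mid M\,]$ are columns of $A$ or unit vectors. Hence every square submatrix $T'$ of $T$ satisfies
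\begin{equation}\label{eq:minor}
|\det T'| = \frac{|\text{an } m \times m \text{ minor of } [\,A \mid M\,]|}{d} \le \frac{D}{d} < \frac32 .
\end{equation}

A {\em block} is a set $H$ of columns of $T$ that are congruent modulo $\Z^m$. For a block we write
\[
T_H = \theta \one^\top + U, \qquad \theta \in (-\tfrac12, \tfrac12]^m, \quad U \in \Z^{m \times H},
\]
and we let $U^{\piv}$ consist of the pivot rows of $U$. A {\em bordered minor} of $U$ is a minor of $\binom{\one^\top}{U}$ that uses the first row.

\begin{lemma}\label{lem:split}
The columns of $T$ can be partitioned into at most $6D^2$ blocks of type I and at most $D$ blocks of type II, where:
\begin{itemize}
\item in a block of type I, every bordered minor of $U$ is at most $2$;
\item in a block of type II, $U$ is totally unimodular, and if $\theta \ne 0$ then every bordered minor of $U$ is at most $D$.
\end{itemize}
\end{lemma}

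\begin{proof}
The columns of $T$ lie in the lattice $M^{-1}\Z^m$, which contains $\Z^m$ with index $d$. So they form at most $d \le D$ congruence classes, and their entries are multiples of $1/d$. Fix one class and write it as $\theta \one^\top + U$. By \eqref{eq:minor}, the entries of $U$ lie in $\{-1,0,1\}$.

Suppose that some row $i_0$ of $T$ takes a constant value $\alpha$ on a subset $H$ of this class. For $J \subseteq H$ and a set $L$ of $|J|-1$ rows, row operations give
\begin{equation}\label{eq:border}
\det \begin{pmatrix} T_{i_0,J} \\ T_{L,J} \end{pmatrix} = \alpha \cdot \det \begin{pmatrix} \one^\top \\ U_{L,J} \end{pmatrix}.
\end{equation}
If $\alpha \ne 0$, then by \eqref{eq:minor} the bordered minors of $U_H$ are at most $D/(d|\alpha|)$.

Call row $i$ {\em dense} if $\theta_i \ne 0$, in which case $|\theta_i| \ge 1/d$. Call column $j$ {\em marked} if $U_{ij} \ne 0$ for some dense row $i$.

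The unmarked columns form a block of type II. Indeed, on these columns the dense rows of $U$ vanish, and the other rows of $U$ agree with $T$. So the minors of $U$ are integers of absolute value less than $3/2$. If $\theta \ne 0$, any dense row $i$ of $T$ is constant on the block with $|\alpha| = |\theta_i| \ge 1/d$, so the bordered minors are at most $D$.

For the marked columns, choose an inclusion-minimal set $L$ of dense rows such that every marked column of $U$ has a nonzero entry in some row of $L$. We claim that $|L| < 3d$. By minimality, each $i \in L$ has a private column $j(i)$: the entry $s_i := U_{i,j(i)}$ is $\pm 1$, and $U_{i',j(i)} = 0$ for all other $i' \in L$. For $L' \subseteq L$, the submatrix of $T$ with rows $L'$ and columns $j(L')$ is $\mathrm{diag}(s_i) + \theta_{L'}\one^\top$. Taking its determinant and using \eqref{eq:minor}, we get
\[
\Big| 1 + \sum_{i \in L'} s_i \theta_i \Big| < \frac32 .
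\]
Apply this to the set of $i \in L$ with $s_i\theta_i > 0$, and to the set with $s_i\theta_i < 0$. The first has fewer than $d/2$ elements and the second has fewer than $5d/2$, which proves the claim.

Assign each marked column $j$ to one pair $(i,s) \in L \times \{-1,1\}$ with $U_{ij} = s$. This gives at most $6d$ blocks. On the block of $(i,s)$, row $i$ of $T$ is constant with $|\alpha| = |\theta_i + s| \ge 1/2$. Its bordered minors are thus integers of absolute value less than $3$, so it has type I. Summing over the at most $d$ classes completes the proof.
\end{proof}

To return from $U$ to $A$ we use the following fact, valid for every block $H$ and every $v \in \R^H$:
\begin{equation}\label{eq:back}
U^{\piv} v = 0 \ \text{ and } \ \theta\,(\one^\top v) = 0 \quad \Longrightarrow \quad \|A_H v\|_\infty = \|Uv\|_\infty .
\end{equation}
Indeed, $T_H v = Uv$, and this vector vanishes on the pivot rows. So only the unit columns of $M$ contribute to $A_H v = M U v$.

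\subsection{Coloring the Blocks}\label{sec:blocks}

For blocks of type I we need the theorem of Veselov and Chirkov. We include a short proof, since the algorithm has to follow it.

\begin{lemma}[\cite{vc09}]\label{lem:vc}
Let $W$ be an integer matrix with $s$ columns whose $s \times s$ minors are at most $2$, and let $b$ be an integer vector. If $P = \{t \in \R^s : Wt \le b\}$ is a full-dimensional polytope, then it contains an integer point.
\end{lemma}

\begin{proof}
We use induction on $s$, the case $s = 0$ being trivial. Choose an inequality that defines a facet. After a unimodular change of coordinates it reads $q t_1 \le b_1$ with an integer $q \ge 1$. Let $W'$ be $W$ without its first column. It has full column rank because $P$ is bounded, and its maximal minors are at most $2/q$. Hence $q \le 2$.

If $q = 1$, apply induction to the facet $t_1 = b_1$. If $q = 2$, the maximal minors of $W'$ are at most $1$, so every nonempty slice of $P$ at an integer value of $t_1$ has integral vertices. Such a slice exists. The vertices of $P$ are half-integral, so $t_1$ ranges over an interval of positive length with half-integral endpoints, and that interval contains an integer.
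\end{proof}

This proof can be carried out in polynomial time with linear programming and Hermite normal forms. It can fail only if $q \ge 3$, if an endpoint of the interval is not half-integral, or if the chosen vertex of the slice is not integral. Each case exhibits an $s \times s$ minor of $W$ of absolute value at least $3$.

\begin{lemma}\label{lem:one}
Every block $H$ of type I has a subset $F_H$ with $|F_H| \le 9k$ and the following property. For every $w \in \{-1,1\}^{F_H}$ there is $x \in \{-1,1\}^H$ with $\|A_H(x-w)\|_\infty \le 2$.
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:union} to $\binom{\one^\top}{U^{\piv}}$, which has $k+1$ rows. We get $X \subseteq H$ with $|H \setminus X| \le 3(k+1)$ and disjoint bases $X_1, X_2, X_3 \subseteq X$. We put $H \setminus X$ into $F_H$ and set $x = w$ there. If $X$ is empty we are done. Otherwise restrict all matrices and vectors to $X$. Let $E$ be a maximal linearly independent set of rows of $\binom{\one^\top}{U^{\piv}}$ that includes the first row, and let $V$ consist of the non-pivot rows of $U$.

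We first complete the choice of $F_H$. The determinant of $E_{X_1}$ is a bordered minor, so the columns in $X_1$ generate a sublattice of index at most $2$ in $E\Z^X$. After adding at most one more column, they generate all of $E\Z^X$. Thus $E\one = Eq$ for an integer vector $q$ supported on $X_1$ and at most one further column. Let $X_0$ be the set of coordinates where $q$ is odd, and let $F_H := (H \setminus X) \cup X_0$. Then $|F_H| \le 3(k+1) + (k+2) \le 9k$, and $X_0$ is disjoint from $X_2$ or from $X_3$.

Now let $w$ be given, and recall that it is zero on $X \setminus X_0$. Put $p := (w+\one)/2 \in [0,1]^X$, and consider the polytope
\[
P := \{ z \in [0,1]^X \,:\, Ez = Ep, \ \ \lceil Vp \rceil - \one \le Vz \le \lfloor Vp \rfloor + \one \}.
\]
We check three facts in order to apply Lemma~\ref{lem:vc}.

First, the affine space $Ez = Ep$ contains the integer point $z_0 := (w+q)/2$. Its integer points are therefore the vectors $z_0 + Nt$ with $t$ integral, where the columns of $N$ form a basis of the lattice $\Z^X \cap \ker E$.

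Second, $P$ is full-dimensional in this affine space. The point $p$ satisfies all inequalities strictly, except for the bounds on the coordinates in $X_0$. Move those coordinates slightly into $(0,1)$, and restore $Ez = Ep$ using a basis disjoint from $X_0$. All inequalities are then strict.

Third, in the coordinates $t$, the maximal minors of the constraint matrix are at most $2$. Up to sign, each has the form $\det(YN)$, where $Y$ consists of rows of $V$ and of the identity matrix. Extend $N$ to a unimodular matrix $[\,N' \mid N\,]$. Since $EN = 0$,
\[
\Big| \det \binom{E}{Y} \Big| = |\det (EN')| \cdot |\det (YN)| ,
\]
and $\det(EN')$ is a nonzero integer. Expanding along the identity rows of $Y$ shows that the left side is zero or the absolute value of a bordered minor. So $|\det(YN)| \le 2$.

By Lemma~\ref{lem:vc}, $P$ contains a point $z \in \{0,1\}^X$. Set $x := 2z - \one$ on $X$. Then $x - w = 2(z-p)$ lies in the kernel of $E$, and $\|V(x-w)\|_\infty \le 2$. The lemma follows from \eqref{eq:back}.
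\end{proof}

For type II we combine two steps. The first is the familiar fact that bounded subdeterminants limit how much one extra row can change along an edge of a totally unimodular polytope (compare~\cite{a25}). The second removes the remaining error in that row exactly, using a few kernel vectors of small support.

\begin{lemma}\label{lem:two}
For every block $H$ of type II there is $y \in [-1,1]^H$ with at most $5Dk$ fractional coordinates and $\|A_H y\|_\infty \le 3D$.
\end{lemma}

\begin{proof}
Consider a nonzero vector in $\ker U^{\piv}$ with minimal support. Its support has at most $k+1$ elements. On this support it is a multiple of the cofactor vector $g$ of some pivot rows of $U$. We call $g$ and $-g$ {\em circuits}. By total unimodularity, $\|g\|_\infty \le 1$ and $\|Ug\|_\infty \le 1$. For any set of columns, the circuits supported on it span the part of $\ker U^{\piv}$ supported on it.

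If $\theta \ne 0$, greedily choose circuits $g_1, \dots, g_\ell$ with disjoint supports and $\one^\top g_i \ge 1$. Stop when $\ell = \lceil D \rceil$ or when no further such circuit exists. (It is enough to inspect the fundamental circuits of one basis at each step.) If $\theta = 0$, take $\ell = 0$. Let $H'$ be the set of columns outside the chosen supports.

Let $J \subseteq H'$ be a basis of the columns of $U^{\piv}_{H'}$, so $|J| \le k$. There is a unique $q \in \R^{H'}$ with $U^{\piv} q = 0$ and $q_j = 1$ for $j \notin J$. It is integral by total unimodularity. Put $p := q/2$ and
\[
P := \{ z \in \R^{H'} \,:\, \lfloor p \rfloor \le z \le \lceil p \rceil, \ \ \lfloor Up \rfloor \le Uz \le \lceil Up \rceil \}.
\]
The vertices of $P$ are integral. For any vertex $z$, the vector $x := 2(z-p)$ satisfies
\begin{equation}\label{eq:vertex}
\|x\|_\infty \le 1, \qquad |x_j| = 1 \ \text{ for } j \in H' \setminus J, \qquad U^{\piv} x = 0, \qquad \|Ux\|_\infty \le 1 .
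\end{equation}
If $\theta = 0$, take $y := x$ for any vertex. Do the same if $\theta \ne 0$ and $\ell < \lceil D \rceil$. In that case every circuit supported on $H'$ has coordinate sum zero, so $\one^\top x = 0$.

It remains to treat $\theta \ne 0$ and $\ell = \lceil D \rceil$. The polytope $P \cap \{\one^\top z = \one^\top p\}$ contains $p$. Any vertex of it is a vertex of $P$ or lies on an edge of $P$. The direction of an edge of $P$ is the cofactor vector $g$ of some rows of $U$ and of the identity matrix. Its entries lie in $\{-1,0,1\}$, and $|\one^\top g| \le D$ because $\one^\top g$ is a bordered minor up to sign. The endpoints of the edge are integer points of a unit cube, so they differ by exactly $\pm g$. In either case $P$ has a vertex $z$ with $|\one^\top (z-p)| \le D/2$. The corresponding $x$ satisfies $|\one^\top x| \le D$. Set
\[
y := x - \beta \sum_{i=1}^{\ell} g_i, \qquad \beta := \frac{\one^\top x}{\sum_{i} \one^\top g_i} \in [-1,1] .
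\]
Then $\one^\top y = 0$, and $y \in [-1,1]^H$ because the supports are disjoint.

In all cases $U^{\piv} y = 0$ and $\theta\,(\one^\top y) = 0$. By \eqref{eq:back} and \eqref{eq:vertex}, $\|A_H y\|_\infty = \|Uy\|_\infty \le 1 + \lceil D \rceil \le 3D$. The fractional coordinates lie in $J$ or in the supports of the $g_i$, so there are at most $k + \lceil D \rceil (k+1) \le 5Dk$ of them.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:reduce}]
Partition the columns by Lemma~\ref{lem:split}. For a block $H$ of type I, take $F_H$ from Lemma~\ref{lem:one} and set $y = 0$ on it. For a block $H$ of type II, let $y^H$ be the vector from Lemma~\ref{lem:two}, let $F_H$ be its set of fractional coordinates, and set $y = y^H$ on $F_H$. The union $F$ of the sets $F_H$ has at most $6D^2 \cdot 9k + D \cdot 5Dk \le 60D^2k$ elements.

Given $w \in \{-1,1\}^F$, color each block of type I by Lemma~\ref{lem:one}. Color a block of type II by $w$ on $F_H$ and by $y^H$ elsewhere. The contribution of a block $H$ to $Ax$ differs from its contribution to $A_F(w-y)$ by at most $2$ for type I, and by at most $3D$ for type II. The total difference is at most $12D^2 + 3D^2$.
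\end{proof}

\subsection{Partial Rounding}

To apply Theorem~\ref{thm:rothvoss} we need a lower bound on Gaussian measure that does not depend on $m$. Dadush, Nikolov, Talwar, and Tomczak-Jaegermann~\cite{dntt18} derive such bounds from volumes of coordinate sections. In our setting a direct count is enough.

\begin{proof}[Proof of Lemma~\ref{lem:partial}]
We may assume that no entry of $A$ is a witness. We describe one round, in which $A$ is restricted to the $r$ coordinates that are still fractional. Let $\varepsilon, \delta, n_0$ be as in Theorem~\ref{thm:rothvoss}. If $r < n_0 + (2/\delta) \ln (4D)$, round all these coordinates arbitrarily, with error $O(D \log (2D))$, and stop.

Otherwise let $\lambda := CD$ for a large constant $C$, and let $K := \{v \in \R^r : \|Av\|_\infty \le \lambda\}$. For a standard Gaussian vector $g \in \R^r$, consider the polyhedron of all $v$ in the closed orthant of $g$ that satisfy
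\[
\lfloor Ag/\lambda \rfloor \le Av \le \lceil Ag/\lambda \rceil .
\]
It contains $g/\lambda$. Let $v(g)$ be a vertex of it that minimizes $\|v\|_1$, which is a linear function on the orthant. Then $\|v(g)\|_1 \le \|g\|_1/\lambda$ and $g \in \lambda v(g) + K$. By Cramer's rule, $v(g) = u/q$ with $u \in \Z^r$, where the positive integer $q$ is $1$ or the absolute value of a minor of $A$.

If $q > D$ with probability at least $1/4$, then sampling finds a witness in $O(1)$ expected trials. Suppose not. By Markov's inequality, $\|g\|_1 \le 2r$ with probability at least $1/2$. So with probability at least $1/4$ we have both $q \le D$ and $\|u\|_1 \le \eta r$, where $\eta := 2/C$. The number of integer vectors $u$ with $\|u\|_1 \le \eta r$ is at most
\[
\eta^{-\eta r} \sum_{u \in \Z^r} \eta^{\|u\|_1} = \Big( \eta^{-\eta} \cdot \frac{1+\eta}{1-\eta} \Big)^r \le e^{\delta r/2}
\]
once $C$ is large enough. Thus at most $D e^{\delta r/2}$ translates of $K$ cover a set of Gaussian measure $1/4$. By Anderson's inequality~\cite{a55}, no translate of $K$ has larger Gaussian measure than $K$. Hence $K$ has measure at least $e^{-\delta r/2}/(4D) \ge e^{-\delta r}$, and Theorem~\ref{thm:rothvoss} applies.

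We alternate between sampling $g$ and running the algorithm of Theorem~\ref{thm:rothvoss}, checking the output each time. In expected polynomial time we either find a witness or fix $\varepsilon r$ further coordinates with error at most $\lambda$. After $O(\log \rho)$ rounds, at most $n/\rho$ coordinates are fractional.
\end{proof}

\section{Rounding, Covering and Packing}

\begin{proof}[Proof of Corollary~\ref{cor:round}]
Apply Lemma~\ref{lem:lsv} to $y - \lfloor y \rfloor$, answering the requests by Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:konig}]
Let $h = O(\Delta^2)$ be an integer bound for the error in Corollary~\ref{cor:round}.

(a) Let $y$ be an optimal fractional cover. Round the vector $y'$ with $y'_j := \min\{1, (h+1) y_j\}$ to $z$, so that $c^\top z \le (h+1)\, c^\top y$. If a set contains an element $j$ with $y'_j = 1$, then $z_j = 1$. Otherwise its row $i$ has $(Ay')_i \ge h+1$, and so $(Az)_i \ge 1$.

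(b) Round an optimal fractional packing $y$ with cost vector $-c$. We obtain $z \in \{0,1\}^n$ with $c^\top z \ge c^\top y$ and $Az \le (h+1)\one$. It remains to split the support of $z$ into few feasible packings.

We claim that any $S \subseteq [n]$ can be partitioned into at most $3\log_2 \Delta + 2$ parts so that no {\em trace} lies inside one part. Here a trace is the intersection of $S$ with a member of $\mathcal F$, provided that it has at least two elements. Call $X \subseteq S$ {\em bad} if every $2$-coloring of $X$ leaves some trace contained in $X$ monochromatic. Remove disjoint inclusion-minimal bad sets $X_1, \dots, X_t$ until what remains is not bad. By minimality, three colors suffice for each $X_i$, and two suffice for the remainder. Using separate colors for these pieces gives a valid partition into $3t+2$ parts.

To bound $t$, consider the rows whose traces lie in $X_i$, restricted to the columns $X_i$. They have discrepancy greater than $1$, so by Ghouila-Houri's theorem they contain a minor of absolute value at least $2$. These $t$ submatrices form a block diagonal submatrix of $A$. Hence $2^t \le \Delta$, which proves the claim.

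Apply the claim to the support of $z$, then to each resulting part, and so on. Each level reduces the largest intersection of a part with a member of $\mathcal F$ by at least one, as long as it is at least two. After $h$ levels we have at most $(3\log_2 \Delta + 2)^h$ feasible packings. The best of them gives the bound.

(c) Apply (a) to $A$ and (b) to $A^\top$, both with unit weights. The two linear programs have the same value by duality.
\end{proof}

The quadratic loss in Theorem~\ref{thm:main} comes from treating the blocks of Lemma~\ref{lem:split} separately. We expect that much less is lost when the entries are small, and that the bound of~\cite{jr22} has the following analogue with $\Delta(A)$ in place of $m$ and $n$.

\begin{conjecture}\label{conj}
For every nonzero integer matrix $A$,
\[
\herdisc(A) \le O\big(\log^{O(1)} (2\Delta(A))\big) \cdot \detlb(A).
\]
\end{conjecture}

\end{document}
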